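\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\title{Levelled series and the failure of Rota's unimodality conjecture for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns the numbers of flats of each rank in subarrangements of the root arrangements of type A: we show that they need not be unimodal and that, after rescaling, they can approach any probability distribution.

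The \emph{Whitney number} $W_k$ of a hyperplane arrangement, or of a matroid, is the number of its flats of rank $k$. In \cite{Rota}, Rota conjectured that the sequence $W_0,W_1,\ldots$ is always unimodal. Mason \cite{Mason} conjectured that it is log-concave (see also \cite[Problem 25]{StanleyPos}). The inequality $W_2^2\geq W_1W_3$ holds for graphs \cite{Stonesifer}, and the first half of the sequence is always nondecreasing, by the top-heavy theorem (see \cite{HW}, \cite{BHMPW}).

Both conjectures were disproved for general matroids in 2026. Larson \cite{Larson} found a graphic matroid of rank $76$ which violates log-concavity. Divoux, Lowen and Wang \cite{DLW} then obtained non-unimodal sequences by applying Whittle's $q$-lift to Larson's matroids, and the four authors together obtained arbitrarily many peaks \cite{DLLW}. The $q$-lift uses all the elements of a finite field $\F_q$, and in these examples $q$ is large. As far as we know, Rota's conjecture has remained open for graphs, and also for real and complex arrangements.

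Graphs are the most classical case. A graph $G$ on $N$ vertices determines a subarrangement of the arrangement of type $A_{N-1}$, and $W_k$ counts the partitions of the vertices into $N-k$ connected blocks. For the complete graph these are Stirling numbers, which are unimodal and asymptotically normal \cite{Harper}. We prove that both properties fail for other graphs. Every probability measure on $\R$ is a limit of rescaled Whitney distributions of connected graphs (Theorem \ref{thm:limit}). Moreover, for every large $N$ there is a connected graph on $N$ vertices whose Whitney numbers have at least
\[
c\,\frac{\sqrt N}{(\log N)^{5/2}}
\]
peaks, where $c>0$ is a constant (Theorem \ref{thm:peaks}). In particular, Rota's conjecture fails over every field.

The counting scheme resembles that of Gaiffi and Serventi \cite{GS}. To find the Poincar\'e series of maximal De Concini-Procesi models, they form a series with one variable $g_i$ for each level of a forest and compute it by shifting the levels. They then discard certain bad monomials and replace each power $g_i^r$ by a polynomial; other replacements describe other families of arrangements. We choose our replacements first and then build an arrangement which realizes them. One replacement makes the bad monomials negligible. The others give all the levels the same total weight but different mean ranks, so that each level produces its own peak. Our levels consist of vectors or vertices, and no theorem of \cite{GS} is needed in the proofs.

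In Section \ref{sec:pencils} we apply different replacements to the same series. For supersolvable arrangements over $\Q$ no rescaling is needed: up to a shift, their Whitney numbers approximate every finite distribution (Theorem \ref{thm:rational}). We also show that log-concavity fails over $\Q$ in rank $10$, and that unimodality fails for matroids of every rank $r\geq10$, with a number of peaks linear in $r$ (Theorem \ref{thm:ten}). For comparison, the explicit example of \cite{DLLW} has its dip at $W_{79}$.

\section{Basic Notions}

\subsection{Flats and Whitney numbers}

An \emph{arrangement} is a finite set $\A$ of nonzero, pairwise non-proportional vectors in a vector space; they are the linear forms which define the hyperplanes. A subset $F\subset\A$ is a \emph{flat} if $F=\A\cap\langle F\rangle$, and its rank is $\rk F=\dim\langle F\rangle$. We put
\[
W_\A(t)=\sum_{F\text{ flat}}t^{\rk F}=\sum_k W_k\,t^k .
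\]
This polynomial is multiplicative on direct sums.

All graphs are finite and simple, and $e(G)$ denotes the number of edges of $G$. We identify $G$ with the arrangement which has one vector $\varepsilon_u-\varepsilon_v$ for each edge $uv$, where the $\varepsilon_u$ are linearly independent. Over any field, its flats correspond to the partitions of the vertex set into blocks inducing connected subgraphs. Gluing two graphs at a vertex gives their direct sum.

\begin{defin}
A sequence $(W_k)$ has \textbf{at least $s$ peaks} if there are indices $k_1<l_1<k_2<\cdots<l_{s-1}<k_s$ such that $W_{k_i}>W_{l_i}<W_{k_{i+1}}$ for every $i<s$.
\end{defin}

A sequence is unimodal exactly when it does not have two peaks.

\subsection{Parallel connections}

A \emph{pointed arrangement} is an arrangement $\Gamma$ with a distinguished vector. We write
\[
W_\Gamma(t)=t\,A_\Gamma(t)+B_\Gamma(t),
\]
where the first summand counts the flats which contain the distinguished vector and the second counts the others.

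\begin{defin}
Let $e\in\A$. Place a copy of $\Gamma$ in a larger space so that its distinguished vector is $e$ and $\langle\A\rangle\cap\langle\Gamma\rangle=\langle e\rangle$. We say that $\A\cup\Gamma$ is obtained by \textbf{attaching} $\Gamma$ at $e$.
\end{defin}

This is the parallel connection of matroid theory. For graphs it means gluing along an edge. The next two lemmas are standard.

\begin{lemma}\label{lem:glue}
A subset $F\subset\A\cup\Gamma$ is a flat if and only if $F_1=F\cap\A$ and $F_2=F\cap\Gamma$ are flats of $\A$ and $\Gamma$. In this case $\rk F=\rk F_1+\rk F_2$ if $e\notin F$, and $\rk F=\rk F_1+\rk F_2-1$ if $e\in F$.
\end{lemma}
\begin{proof}
The condition is clearly necessary. Suppose that $F_1,F_2$ are flats, with spans $X_1,X_2$. The spaces $X_1\cap\langle e\rangle$, $X_2\cap\langle e\rangle$ and $X_1\cap X_2$ all equal $\langle e\rangle$ if $e\in F$, and all vanish otherwise. This gives the rank. It also gives
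\[
(X_1+X_2)\cap\langle\A\rangle=X_1+(X_2\cap\langle e\rangle)=X_1,
\]
and likewise $(X_1+X_2)\cap\langle\Gamma\rangle=X_2$. Hence $F$ is a flat.
\end{proof}

\begin{lemma}\label{lem:half}
For every $e\in\A$, there are at least as many flats avoiding $e$ as flats containing $e$.
\end{lemma}
\begin{proof}
Let $F$ be a flat containing $e$. Extend $e$ to a basis of $\langle F\rangle$ with vectors of $F$. The other basis vectors span a flat $F'$ which avoids $e$, and $F'$ determines $F$ because $\langle F\rangle=\langle F',e\rangle$.
\end{proof}

We will use three pointed arrangements.
\begin{itemize}
\item A single vector has $A=B=1$. Attaching it changes nothing.
\item The \emph{pencil} $\Pc_m$ consists of the distinguished vector $e$ and $m\geq1$ vectors $y+\lambda e$, where $y\notin\langle e\rangle$. It exists over every field with at least $m$ elements, and has $A=1+t$, $B=1+mt$.
\item The \emph{book} $\Bc_h$ is the graph made of $h$ triangles sharing the distinguished edge. A triangle is a copy of $\Pc_2$, so Lemma \ref{lem:glue} gives $A=(1+t)^h$, $B=(1+2t)^h$.
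\end{itemize}

\subsection{Polynomials as distributions}

Let $f=\sum_k f_kt^k$ be a nonzero polynomial with nonnegative coefficients. Its \emph{law} is the probability measure which gives mass $f_k/f(1)$ to the integer $k$. Thus the law of $W_\A$ is the distribution of the rank of a uniformly random flat.

We denote by $\dist(f,f')$ the total variation distance between the laws of $f$ and $f'$, that is, the largest difference between the masses they give to a set. For polynomials with nonnegative coefficients we have
\begin{equation}\label{eq:sum}
\dist(f+f',f)\leq\frac{f'(1)}{f(1)+f'(1)},
\end{equation}
\begin{equation}\label{eq:product}
\dist(f_1f_2,f_1'f_2')\leq\dist(f_1,f_1')+\dist(f_2,f_2'),
\end{equation}
since sums give mixtures of laws and products give convolutions.

The law of a product of at most $N$ factors $1+ct$, with $c>0$, is that of a sum $X$ of independent Bernoulli variables with means $c/(1+c)$. Hoeffding's inequality \cite{Hoeffding} states that, for $x>0$,
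\begin{equation}\label{eq:hoeffding}
\Pr\bigl(|X-\mathbb{E}X|\geq x\bigr)\leq 2\exp(-2x^2/N).
\end{equation}
All logarithms are natural.

\section{Whitney Numbers of Subarrangements of Type $A$}

\subsection{The series of a levelled arrangement}

\begin{defin}
A \textbf{levelled arrangement} is an arrangement with a partition $\A=\A_0\sqcup\A_1\sqcup\cdots$ into possibly empty levels. Its series is
\[
p_\A(t;g_0,g_1,\ldots)=\sum_{F\text{ flat}}t^{\rk F}\prod_{i\geq0}g_i^{|F\cap\A_i|}.
\]
A monomial of $p_\A$ is \textbf{bad} if it is divisible by $g_0$.
\end{defin}

Choose a pointed arrangement $\Gamma_i$ for every level $i$. Let $\A'$ be obtained from $\A$ by attaching a new copy of $\Gamma_i$ at each vector of $\A_i$, for all $i$. The following rule is the analogue for flats of the substitution rules known for Tutte polynomials (see \cite{Brylawski}, \cite{Sokal}).

\begin{prop}\label{prop:subst}
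The polynomial $W_{\A'}$ is obtained from $p_\A$ by the replacements
\[
g_i^r\longmapsto A_{\Gamma_i}^{\,r}\,B_{\Gamma_i}^{\,|\A_i|-r}\qquad(i\geq0,\ 0\leq r\leq|\A_i|).
\]
More precisely, the monomial of a flat $F$ becomes the generating polynomial of the flats of $\A'$ which meet $\A$ in $F$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:glue} once for each $e\in\A$. A flat of $\A'$ which meets $\A$ in $F$ amounts to a choice, for each $e$, of a flat $F_e$ of the copy attached at $e$, such that $e\in F_e$ if and only if $e\in F$. This choice adds $\rk F_e-1$ to the rank when $e\in F$, and $\rk F_e$ otherwise. So each $e\in F$ contributes a factor $A$, and each $e\notin F$ a factor $B$.
\end{proof}

Bad monomials may account for almost all the flats of $\A$. Their weight after the replacement can nevertheless be bounded without counting them.

\begin{prop}\label{prop:bad}
The proportion of the flats of $\A'$ which come from bad monomials is at most $|\A_0|\,A_{\Gamma_0}(1)/B_{\Gamma_0}(1)$.
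\end{prop}
\begin{proof}
Fix $e\in\A_0$, and perform all the attachments except the one at $e$. Suppose that the resulting arrangement has $\alpha$ flats containing $e$ and $\beta$ flats avoiding $e$. By Lemma \ref{lem:half}, $\alpha\leq\beta$. By Lemma \ref{lem:glue}, $\A'$ has $\alpha A_{\Gamma_0}(1)$ flats containing $e$ and $\beta B_{\Gamma_0}(1)$ flats avoiding $e$. The proportion containing $e$ is therefore at most $A_{\Gamma_0}(1)/B_{\Gamma_0}(1)$. Now sum over $e\in\A_0$.
\end{proof}

\subsection{Cones over levelled graphs}

A set of vertices of a graph is \emph{independent} if no two of them are adjacent.

\begin{defin}
A \textbf{levelled graph} is a graph $H$ in which each vertex $v$ has a level $l(v)\geq1$. Its series is
\[
I_H(g_1,g_2,\ldots)=\sum_{S\text{ independent}}\ \prod_{v\in S}g_{l(v)}.
\]
\end{defin}

The specialization $\ind_H(t)=I_H(t,t,\ldots)$ is the independence polynomial of $H$, which does not depend on the levels.

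The \emph{cone} $\widehat H$ is obtained by adding a new vertex and joining it to every vertex $v$ of $H$ by an edge $s_v$. We give level $l(v)$ to $s_v$ and level $0$ to the edges of $H$. For a pointed arrangement $\Gamma$, we denote by $\widehat H(\Gamma)$ the result of attaching $\Gamma$ at every edge of level $0$.

\begin{prop}\label{prop:cone}
The monomials of $p_{\widehat H}$ which are not bad sum to $I_H(tg_1,tg_2,\ldots)$. Consequently
\[
\dist\bigl(W_{\widehat H(\Gamma)},\ B_\Gamma^{\,e(H)}\ind_H\bigr)\leq e(H)\,\frac{A_\Gamma(1)}{B_\Gamma(1)}.
\]
\end{prop}
\begin{proof}
The vectors $s_v$ are linearly independent, and an edge $uv$ of $H$ is the vector $s_u-s_v$. Hence $\{s_v:v\in S\}$ is a flat if and only if $S$ is independent, and then its rank is $|S|$. This proves the first claim.

For the second, take $\Gamma_0=\Gamma$ and let the other $\Gamma_i$ be single vectors. By Proposition \ref{prop:subst}, the monomials which are not bad contribute $B_\Gamma^{\,e(H)}\ind_H$. The bound follows from Proposition \ref{prop:bad} and \eqref{eq:sum}.
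\end{proof}

The variables of positive level admit a second kind of replacement, the usual substitution of graphs into vertices.

\begin{lemma}\label{lem:vertices}
Let $D_1,D_2,\ldots$ be graphs. Form $H'$ by replacing each vertex of $H$ of level $i$ with a copy of $D_i$, and joining completely the copies which replace adjacent vertices. Then
\[
\ind_{H'}=I_H(\ind_{D_1}-1,\ \ind_{D_2}-1,\ \ldots).
\]
\end{lemma}
\begin{proof}
An independent set of $H'$ consists of an independent set $S$ of $H$ and a nonempty independent set in the copy which replaces each vertex of $S$.
\end{proof}

We now look for a graph in which almost every independent set lies in a single level. A complete multipartite graph has this property, but it has so many edges that the factor $B_\Gamma^{\,e(H)}$ coming from books would blur the peaks. A sparse random subgraph avoids this difficulty. The corresponding phenomenon for random bipartite graphs is well known (see \cite{DFJ}).

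\begin{lemma}\label{lem:sparse}
Fix integers $\ell\geq2$ and $u\geq3$. For every large $n$ there is a levelled graph $H$, with $n$ vertices in each of the levels $1,\ldots,\ell$ and with $O(n\log n)$ edges, such that
\[
I_H=1+\sum_{i=1}^{\ell}\bigl((1+g_i)^n-1\bigr)+E(g_1,\ldots,g_\ell),
\]
where $E$ has nonnegative coefficients and $E(u,\ldots,u)\leq n^{-8}(1+u)^n$.
\end{lemma}
\begin{proof}
Choose $\delta\in(0,1)$ so small that $(\mathrm{e}u/\delta)^{\delta\ell}\leq2$, and put $\theta=10\log n/(\delta n)$. Join each pair of vertices of different levels with probability $\theta$, independently, and put no edges inside a level. Call a set of vertices \emph{mixed} if it meets at least two levels. The formula for $I_H$ holds with $E$ equal to the sum of the monomials of the mixed independent sets. We give weight $u^{|S|}$ to a set $S$ and estimate the total weight of these sets.

The sets with fewer than $\delta n$ vertices in every level have total weight
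\[
\Bigl(\sum_{y<\delta n}\binom ny u^y\Bigr)^{\ell}
\leq\Bigl((u/\delta)^{\delta n}(1+\delta)^n\Bigr)^{\ell}
\leq(\mathrm{e}u/\delta)^{\delta\ell n}\leq2^n .
\]
Every other mixed set consists of $y\geq\delta n$ vertices of some level and $z\geq1$ vertices outside that level. It is independent with probability at most $(1-\theta)^{yz}\leq n^{-10z}$. So, for large $n$,
\[
\mathbb{E}\bigl[E(u,\ldots,u)\bigr]
\leq2^n+\ell(1+u)^n\sum_{z\geq1}(\ell nu)^zn^{-10z}
\leq\tfrac13\,n^{-8}(1+u)^n .
\]
The expected number of edges is at most $\ell^2n^2\theta$. By Markov's inequality, each of the events $E(u,\ldots,u)>n^{-8}(1+u)^n$ and $e(H)>3\ell^2n^2\theta$ has probability at most $1/3$. Some graph avoids both.
\end{proof}

\subsection{Limit laws and peaks}

Two isolated vertices and a triangle have independence polynomials $(1+t)^2$ and $1+3t$. Both take the value $4$ at $t=1$, while their laws have means $1$ and $3/4$. This lets us move the levels apart without changing their weights.

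\begin{prop}\label{prop:main}
Fix integers $\ell\geq2$, $J\geq1$ and $j_1,\ldots,j_\ell\in\{0,\ldots,J\}$. There is a constant $C\geq1$ with the following property. For every large $n$ there are a connected graph $G$ with at most $Cn(\log n)^2$ vertices and an integer $M\geq0$ such that
\begin{equation}\label{eq:main}
\dist\Bigl(W_G,\ \sum_{i=1}^{\ell}(1+2t)^M(1+t)^{2j_in}(1+3t)^{(J-j_i)n}\Bigr)\leq n^{-6}.
\end{equation}
Each summand has degree less than the number of vertices of $G$.
\end{prop}
\begin{proof}
Take $H$ from Lemma \ref{lem:sparse}, with $u=4^J-1$. Let $D_i$ be the disjoint union of $2j_i$ isolated vertices and $J-j_i$ triangles. Then
\[
\ind_{D_i}=(1+t)^{2j_i}(1+3t)^{J-j_i},\qquad \ind_{D_i}(1)-1=u .
\]
Form $H'$ as in Lemma \ref{lem:vertices}. It has between $2J\ell n$ and $3J\ell n$ vertices, and $e(H')\leq3J\ell n+9J^2e(H)=O(n\log n)$.

Put $f=\sum_i(\ind_{D_i})^n$. By Lemmas \ref{lem:vertices} and \ref{lem:sparse},
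\[
\ind_{H'}=\bigl(f-(\ell-1)\bigr)+E',
\]
where both summands have nonnegative coefficients and $E'(1)\leq n^{-8}(1+u)^n$. We have $f(1)=\ell(1+u)^n$ and $\ind_{H'}(1)\geq(1+u)^n$. Comparing both $f$ and $\ind_{H'}$ with $f-(\ell-1)$ by means of \eqref{eq:sum}, we get
\begin{equation}\label{eq:first}
\dist(\ind_{H'},f)\leq n^{-8}+4^{-n}.
\end{equation}

Now let $h=\lceil20\log n\rceil$, so that $(2/3)^h\leq n^{-8}$. Put $G=\widehat{H'}(\Bc_h)$ and $M=h\,e(H')$. Thus $G$ is the cone over $H'$, with $h$ new triangles on each edge of $H'$. By Proposition \ref{prop:cone},
\begin{equation}\label{eq:second}
\dist\bigl(W_G,(1+2t)^M\ind_{H'}\bigr)\leq e(H')(2/3)^h=O(n^{-7}\log n).
\end{equation}
For large $n$, \eqref{eq:main} follows from \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:product}.

Finally, $G$ has $M+1$ more vertices than $H'$. Its number of vertices is therefore $O(n(\log n)^2)$ and exceeds $M+2Jn$, which bounds the degree of each summand.
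\end{proof}

All the summands in \eqref{eq:main} take the same value $3^M4^{Jn}$ at $t=1$. So the law of their sum is the mixture of their laws with equal weights. The $i$-th law has mean
\begin{equation}\label{eq:mean}
\frac{2M}{3}+\frac{3Jn}{4}+\frac{j_in}{4}.
\end{equation}

\begin{teo}\label{thm:limit}
Let $\mu$ be a Borel probability measure on $\R$. There are connected graphs $G_n$ and real numbers $a_n$, $b_n$, with $b_n\to+\infty$, such that the rank $X_n$ of a uniformly random flat of $G_n$ satisfies
\[
\frac{X_n-a_n}{b_n}\longrightarrow\mu\qquad\text{in distribution.}
\]
\end{teo}
\begin{proof}
Suppose first that $\mu$ is the average of the point masses at nonnegative integers $j_1,\ldots,j_\ell$, where $\ell\geq2$ and repetitions are allowed. Take the graphs of Proposition \ref{prop:main}, with $J\geq1$ an upper bound for the $j_i$. Put $a_n=2M/3+3Jn/4$ and $b_n=n/4$. Each summand in \eqref{eq:main} is a product of $O(n(\log n)^2)=o(b_n^2)$ linear factors. By \eqref{eq:hoeffding} and \eqref{eq:mean}, the rescaled law of the $i$-th summand tends to the point mass at $j_i$. So \eqref{eq:main} proves the claim for $\mu$.

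An affine change of $a_n,b_n$ gives the claim for every average of finitely many point masses at rational numbers. These measures are dense for convergence in distribution, which is metrizable. A diagonal argument completes the proof.
\end{proof}

\begin{teo}\label{thm:peaks}
There is a constant $c>0$ such that, for every large $N$, some connected graph on $N$ vertices has Whitney numbers with at least $c\sqrt N/(\log N)^{5/2}$ peaks.
\end{teo}
\begin{proof}
Let $C$ be the constant of Proposition \ref{prop:main} for $\ell=2$, $J=1$ and $(j_1,j_2)=(0,1)$. Put $L=\lceil4\sqrt{N\log N}\,\rceil$, and let $s$ be the largest integer such that
\[
2^{s+2}L\,C(\log N)^2\leq N .
\]
Then $2^s\geq c\sqrt N/(\log N)^{5/2}$ for a constant $c>0$. We will find $2^s$ peaks.

For $0\leq i<s$, let $G_i$ be the graph given by Proposition \ref{prop:main} for $n_i=2^{i+2}L$. We have $\sqrt N\leq n_i\leq N$, and these graphs have at most $N$ vertices in total. Glue them at one vertex, and add pendant edges until there are exactly $N$ vertices. For the resulting graph $G$, the polynomial $W_G$ is the product of the $W_{G_i}$ and a power of $1+t$.

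Replace each factor $W_{G_i}$ by its approximation in \eqref{eq:main}, and expand. By \eqref{eq:mean}, the two summands belonging to $G_i$ have means which differ by $2^iL$. By \eqref{eq:product}, the law of $W_G$ is therefore within $sN^{-3}\leq N^{-2}$ of the average of $2^s$ laws with means
\[
a,\quad a+L,\quad\ldots,\quad a+(2^s-1)L,
\]
for some real number $a$. Each of them is the law of a product of at most $N$ linear factors.

Let $U_j$ be the open interval of centre $a+jL$ and radius $L/4$. By \eqref{eq:hoeffding}, the $j$-th law gives mass at most $2\exp(-L^2/(8N))\leq2N^{-2}$ to the complement of $U_j$. This has two consequences for the law of $W_G$.
\begin{itemize}
\item Each $U_j$ has mass at least $2^{-s}(1-2N^{-2})-N^{-2}\geq2^{-s-1}$. It contains at most $L$ integers, so one of them has mass at least $1/(2^{s+1}L)\geq1/N$.
\item Each integer outside all the $U_j$ has mass at most $3N^{-2}<1/N$.
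\end{itemize}
Consecutive intervals are separated by a gap of length $L/2$, which contains an integer. Hence there are at least $2^s$ peaks.
\end{proof}

\begin{cor}
Rota's unimodality conjecture fails for graphic matroids, and hence for hyperplane arrangements over every field.
\end{cor}

\section{Arrangements Obtained from Pencils}\label{sec:pencils}

We now attach pencils instead of books. We recall from \cite[Theorem 4.3]{BEZ} that an arrangement of rank $r$ is \emph{supersolvable} if either $r\leq2$, or it has a supersolvable flat $F$ of rank $r-1$ such that the span of any two vectors outside $F$ contains a vector of $F$. It follows that attaching a pencil preserves supersolvability. We also recall that a chordal graph, that is, a graph with no induced cycle of length at least four, is supersolvable \cite{StanleySS}.

\subsection{Supersolvable arrangements over $\Q$}

Define levelled graphs $H_d$ recursively, starting from the empty graph $H_0$. To obtain $H_d$, raise all the levels of $H_{d-1}$ by two, add an isolated vertex of level $2$, and then add a vertex of level $1$ adjacent to all the others. If $[2]$ denotes the shift $g_i\mapsto g_{i+2}$, then
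\[
I_{H_d}=g_1+(1+g_2)\,I_{H_{d-1}}[2].
\]
By induction,
\begin{equation}\label{eq:threshold}
I_{H_d}=\sum_{i=1}^{d}g_{2i-1}\prod_{j=1}^{i-1}(1+g_{2j})+\prod_{j=1}^{d}(1+g_{2j}).
\end{equation}

\begin{teo}\label{thm:rational}
Let $f=a_1t+\cdots+a_dt^d$ be a nonzero polynomial with nonnegative real coefficients, and let $\epsilon>0$. There are a supersolvable arrangement $\A$ over $\Q$ and an integer $s\geq0$ such that $\dist(W_\A,t^sf)<\epsilon$.
\end{teo}
\begin{proof}
After approximating and rescaling, we may assume that the $a_i$ are integers. Let $b$ be a positive integer. In $H_d$, replace each vertex of even level with a complete graph on $b$ vertices. Replace the vertex of level $2i-1$ with a complete graph on $a_ib^{d+2-i}$ vertices, which is empty if $a_i=0$. By Lemma \ref{lem:vertices} and \eqref{eq:threshold}, the resulting graph $H$ has
\[
\ind_H=\sum_{i=1}^da_ib^{d+2-i}\,t(1+bt)^{i-1}+(1+bt)^d=b^{d+1}f+O(b^d),
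\]
coefficientwise. Fix $b$ so large that $\dist(\ind_H,f)<\epsilon/2$.

Put $s=e(H)$ and $\A=\widehat H(\Pc_m)$. Proposition \ref{prop:cone} and \eqref{eq:product} give
\[
\dist\bigl(W_\A,(1+mt)^s\ind_H\bigr)\leq\frac{2s}{m+1},\qquad
\dist\bigl((1+mt)^s,t^s\bigr)\leq\frac{s}{m+1}.
\]
Hence $\dist(W_\A,t^sf)<\epsilon$ for large $m$.

The graph $\widehat H$ is built from the empty graph by adding disjoint complete graphs and vertices adjacent to all the previous ones. Neither operation creates an induced cycle of length at least four. So $\widehat H$ is supersolvable, and therefore so is $\A$.
\end{proof}

\begin{rem}
In particular, any prescribed ordering occurs among $d$ consecutive Whitney numbers of some supersolvable rational arrangement. For the independent sets of graphs, the corresponding statement is due to Alavi, Malde, Schwenk and Erd\H{o}s \cite{AMSE}, who also use joins and unions of complete graphs.
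\end{rem}

\subsection{Examples of small rank}

Pencils can be assembled along a levelled tree. Let $\T(m_1)=\Pc_{m_1}$. Let $\T(m_1,\ldots,m_\ell)$ be obtained from $\Pc_{m_1}$ by attaching $\T(m_2,\ldots,m_\ell)$ at each vector other than the distinguished one. If the distinguished vector has level $0$ and the others have level $1$, the series of $\Pc_{m_1}$ is
\[
1+m_1tg_1+tg_0\,(1+tg_1^{m_1}).
\]
Write $A,B$ for the polynomials of $\T(m_1,\ldots,m_\ell)$, and $A[1],B[1]$ for those of $\T(m_2,\ldots,m_\ell)$. Proposition \ref{prop:subst} gives the recursion
\[
A=B[1]^{m_1}+t\,A[1]^{m_1},\qquad B=B[1]^{m_1}+m_1t\,A[1]\,B[1]^{m_1-1}.
\]
For $\T(2,m)$ we have $A[1]=1+t$ and $B[1]=1+mt$, so that
\begin{align*}
A&=1+(2m+1)t+(m^2+2)t^2+t^3,\\
B&=1+(2m+2)t+(m^2+2m+2)t^2+2mt^3 .
\end{align*}

Let $\Rc_m$ consist of three copies of $\T(2,m)$ attached at a single vector. It is supersolvable, has rank $10$ and $6m+7$ vectors, and exists over every field with at least $m$ elements. It is modelled on the theta graph of \cite{Larson}: each long path of that graph is replaced here by an arrangement whose rank does not grow with $m$. By Lemma \ref{lem:glue}, $W_{\Rc_m}=B^3+tA^3$. In particular,
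\begin{equation}\label{eq:top}
\begin{aligned}
W_7&=m^6+6m^5+30m^4+84m^3+90m^2+48m+23,\\
W_8&=15m^4+24m^3+36m^2+6m+15,\\
W_9&=8m^3+3m^2+6 .
\end{aligned}
\end{equation}

The \emph{$q$-lift} \cite{Whittle} of an arrangement $\A\subset V$ over $\F_q$ is
\[
\widetilde\A=\{(0,1)\}\cup\{(v,\lambda):v\in\A,\ \lambda\in\F_q\}\subset V\oplus\F_q .
\]
Its flats containing $(0,1)$ correspond to the flats of $\A$. Its other flats correspond to the pairs formed by a flat $F$ of $\A$ and a linear form on $\langle F\rangle$. Hence (see \cite{BQ})
\begin{equation}\label{eq:lift}
W_{\widetilde\A}(t)=W_\A(qt)+t\,W_\A(t).
\end{equation}
In the second part of the next theorem we apply direct sums and lifts to $\Rc_m$, following the method of \cite{DLW} and \cite{DLLW}.

\begin{teo}\label{thm:ten}
\begin{enumerate}
\item The rational arrangement $\Rc_{26}$, which has rank $10$ and $163$ vectors, satisfies $W_8^2<W_7W_9$.
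\item For every $r\geq10$ there is a matroid of rank $r$ whose Whitney numbers have at least $1+\lfloor(r-1)/9\rfloor$ peaks.
\end{enumerate}
\end{teo}
\begin{proof}
For $m=26$, formula \eqref{eq:top} gives
\[
W_7=395451807,\qquad W_8=7300971,\qquad W_9=142642 .
\]
Thus $W_7>53W_8$ and $53W_9>W_8$, which proves the first part.

For the second part, let $m=4^a$ and $q=8^a=m^{3/2}$, with $a\to\infty$. In both $A$ and $B$ the coefficient of $t^k$ is $O(m^k)$, so the same holds for $W_{\Rc_m}$. Hence $q^kW_k=O(m^{15})$ for $k\leq6$, and also $q^{10}W_{10}=m^{15}$. Together with \eqref{eq:top}, this gives
\[
m^{-33/2}\,W_{\Rc_m}(qt)\longrightarrow t^7(1+8t^2).
\]
Write $r-1=9s+j$ with $0\leq j\leq8$. Let $\A$ be the direct sum, over $\F_q$, of $s$ copies of $\Rc_m$ and $j$ single vectors. The coefficients of $W_\A(t)$ are $O(m^{6s})$, so \eqref{eq:lift} gives
\[
m^{-33s/2}q^{-j}\,W_{\widetilde\A}(t)\longrightarrow t^{7s+j}(1+8t^2)^s .
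\]
The limit has degree $r-1$ and has $s+1$ positive coefficients separated by zeros. So, for large $a$, the numbers $W_0,\ldots,W_{r-1}$ of $\widetilde\A$ have at least $s+1$ peaks. The rank of $\widetilde\A$ is $10s+j+1\geq r$, and truncating its matroid to rank $r$ does not change these numbers.
\end{proof}

\begin{rem}
The two inequalities for $m=26$, together with \eqref{eq:lift} and $53^7>395451807$, show that the $53$-lift of $\Rc_{26}$ has $W_7>W_8<W_9$. Its truncation is an explicit counterexample of rank $10$.

On the other hand, the top-heavy theorem \cite{BHMPW} states that $W_i\leq W_j$ whenever $i\leq j\leq r-i$, and this forces unimodality in rank $r\leq5$. We do not know whether unimodality can fail in ranks $6$ to $9$, or for planar graphs.
\end{rem}

\end{document}
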